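\documentclass[12pt,centertags,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[top=3cm,left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddc}{dd^c}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
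\numberwithin{equation}{section}

\title[Density and excess intersection]{Density and excess intersection of positive closed currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the excess intersection of positive closed currents is analytic. For currents of arbitrary bidegrees on a compact K\"ahler manifold, all density currents lie over one countable family of subvarieties, inside each of which the currents meet in at most the expected dimension. In particular, away from countably many proper subvarieties, every density current is the pull-back of a current on the manifold. We deduce that a current which intersects all subvarieties properly intersects all currents properly, and we characterize the proper intersections of $(1,1)$-currents by their Lelong numbers.
\end{abstract}

\maketitle

\section{Introduction and main results}

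Consider non-zero positive closed currents $T_1,\ldots,T_m$, with $m\ge2$, on a connected compact K\"ahler manifold $(X,\omega)$ of dimension $n$. The theory of densities of Dinh and Sibony \cite{DS} assigns an intersection to them, whatever their singularities. This intersection may have a larger dimension than expected, and in that case it is not a wedge product. Our aim is to show that such an excess is always caused by subvarieties of $X$.

Let $(p_i,p_i)$ be the bidegree of $T_i$, and put $q_i=n-p_i$, $p=\sum p_i$ and $q=\sum q_i$. Positivity is meant in the strong sense, so that
$$\bT=T_1\otimes\cdots\otimes T_m$$
is positive on $X^m$. Let $\pi:N\Delta\to\Delta\simeq X$ be the normal bundle of the diagonal, and let $A_\lambda$ be the dilation of its fibers by $\lambda\in\C^*$. Identify a neighbourhood of $\Delta$ in $X^m$ with a neighbourhood of the zero section by a diffeomorphism $\tau$ which induces the identity on $\Delta$ and on $N\Delta$. A \textbf{density current} is a limit value $R$ of $(A_\lambda)_*\tau_*\bT$ as $\lambda\to\infty$.

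By \cite{DS}, density currents exist, do not depend on $\tau$, and are positive, closed and invariant under the $A_\lambda$. Their \textbf{h-dimension}
$$h(T_1,\ldots,T_m)=\max\{\ell\ge0:\ R\wedge\pi^*\omega^\ell\ne0\}$$
does not depend on $R$. We give it the value $-\infty$ when $R=0$. For currents of integration it is the dimension of the intersection. We say that the $T_i$ \textbf{intersect properly} if $h(T_1,\ldots,T_m)\le n-p$. Again by \cite{DS}, this means that every density current has the form $\pi^*S$, and then $S$ is a positive closed current in the class $\{T_1\}\smile\cdots\smile\{T_m\}$. (If $p>n$, it means that $R=0$.) The Dinh--Sibony product is this current $S$, when it is unique.

Several sufficient conditions for properness are known. Kaufmann and Vu \cite{KV} proved that the Dinh--Sibony product exists when the product of $(1,1)$-currents is classically defined, and they computed the excess for divisorial singularities. Other conditions involve super-potentials \cite{DNV,Ahn2}, the domain of the Monge--Amp\`ere operator \cite{HKV}, or the convergence of integrals near $\Delta$ \cite{Ahn1,Ngu,NT}. For two currents, one of which has bidegree $(1,1)$, the excess can be studied with Lelong numbers and Siu's theorem, as in \cite{HV,DNN}. To our knowledge, nothing was known about the location of the excess for general currents.

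\begin{definition*}
The \textbf{expected dimension inside} an irreducible subvariety $W\subset X$ is
$$e(W)=\dim W-\sum_{i=1}^m\big(\dim W-h(T_i,[W])\big).$$
\end{definition*}

One obtains it by intersecting each current with $W$ separately and adding the codimensions in $W$. In particular $e(X)=n-p$. Here is our main result.

\begin{theorem}\label{th:main}
There is a finite or countable family $\cW$ of irreducible subvarieties of $X$ with the following property. For every density current $R$ of $(T_1,\ldots,T_m)$ and every $\ell\ge0$, the current $R\wedge\pi^*\omega^\ell$ is carried by the union of the sets $\pi^{-1}(W)$ with $W\in\cW$ and $e(W)\ge\ell$. In particular
\begin{equation}\label{eq:main}
h(T_1,\ldots,T_m)\le\max_W\Big(\sum_{i=1}^m h(T_i,[W])-(m-1)\dim W\Big),
\end{equation}
where $W$ runs over the irreducible subvarieties of $X$, including $X$.
\end{theorem}

No assumption is made on the currents. Since $h(T_i,[W])\le q_i$, we get an analyticity theorem for densities.

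\begin{corollary}\label{cor:siu}
The current $R\wedge\pi^*\omega^\ell$ lies over a countable union of subvarieties of dimension at most $(q-\ell)/(m-1)$. Moreover, there is a countable union $\Sigma$ of proper subvarieties of $X$ such that every density current satisfies
$$\mathbf 1_{\pi^{-1}(X\setminus\Sigma)}R=\pi^*S$$
for some positive closed current $S$ on $X$.
\end{corollary}

When $m=2$ and $T_2$ is a measure, the first assertion is a form of Siu's theorem on the Lelong numbers of $T_1$ \cite{Siu}. For two currents of bidimension $(1,1)$, it says that they can only meet on countably many points, curves and surfaces. Surfaces do occur: take diffuse averages of the lines in the two rulings of a quadric in $\PP^3$. The statement is thus a transcendental counterpart of the fact that space curves which meet often lie on a surface of low degree \cite{Diaz,GK}.

Inequality \eqref{eq:main} also shows that properness can be tested on subvarieties.

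\begin{theorem}\label{th:test}
A positive closed current intersects properly every positive closed current on $X$ if and only if it intersects properly every subvariety of $X$. If $T_1,\ldots,T_{m-1}$ have this property, then $T_1,\ldots,T_m$ intersect properly for every $T_m$.
\end{theorem}

In bidegree $(1,1)$ we obtain a necessary and sufficient condition. It is the classical dimension condition of \cite{Dem,FS}, with the unbounded loci replaced by the sets $E_c(T)=\{x:\nu(T,x)\ge c\}$, where $\nu$ is the Lelong number.

\begin{theorem}\label{th:11}
For positive closed $(1,1)$-currents $T_1,\ldots,T_m$ the following are equivalent.

$(i)$ Every subfamily of at least two of the $T_j$ intersects properly.

$(ii)$ For every $c>0$ and every non-empty $J\subset\{1,\ldots,m\}$, the set $\bigcap_{j\in J}E_c(T_j)$ is empty or has codimension at least $|J|$.
\end{theorem}

By Demailly's regularization theorem \cite{Dem92}, the class of a positive closed $(1,1)$-current can fail to be nef only because of subvarieties along which the current is singular. The next result is a version of this principle in every bidegree.

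\begin{corollary}\label{cor:nef}
If $\{T_1\}\smile\{T_2\}$ contains no positive closed current, then there is an irreducible subvariety $W$, with $0<\dim W<n$, which neither $T_1$ nor $T_2$ intersects properly. In particular, if $X$ has no subvariety of intermediate dimension, the classes of positive closed currents on $X$ are stable under cup product.
\end{corollary}

These results concern the shape of density currents. They do not give uniqueness, which can fail for proper intersections; see Remark \ref{rk:nonunique}.

The proof of Theorem \ref{th:main} is a counting argument. Suppose that part of the intersection is spread over $W$, and choose $N\approx k^{\dim W}$ points at random in this part. The current $\bT^{\otimes N}$ then meets $N!^{m-1}$ different diagonals of $X^{mN}$, one for each way of matching the variables. We detect all these intersections with a single quasi-psh function whose curvature has size $k$, and compare the result with B\'ezout's theorem. On a projective manifold this function would come from the Gram determinant of evaluation functionals on sections of degree $k$. In the K\"ahler case we use the energy of an envelope, following the dictionary of Berman and Boucksom \cite{BB}. The members of $\cW$ play the role of the distinguished varieties of Fulton and MacPherson \cite{Ful}.

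Section \ref{sec:loss} relates $h(T,[W])$ to a loss of mass. The family $\cW$ is constructed in Section \ref{sec:dist}, and the energy is studied in Section \ref{sec:energy}. We prove Theorem \ref{th:main} in Section \ref{sec:count} and its consequences in Section \ref{sec:proper}.

\section{Densities and loss of mass}\label{sec:loss}

We use $\ddc=\frac i\pi\partial\bar\partial$ and $s_+=\max(s,0)$. Fix a smooth convex function $\chi$ with $\chi(s)=s_+$ for $|s|\ge1$.

For a subvariety $Z$ of a compact complex manifold, put
$$Z[s]=\{\dist(\cdot,Z)\le e^{-s}\}.$$
By \cite[Lemma 2.1]{DP} there is a quasi-psh function $u_Z\le0$ such that $e^{2u_Z}=\sum_j\chi_j^2\sum_l|g_{j,l}|^2$, where the $\chi_j$ are cut-off functions and the $g_{j,l}$ are local generators of the ideal of $Z$. We take $u_\varnothing=0$, and $u_Z=-\infty$ if $Z$ is the whole manifold. We shall use the following forms of the \L ojasiewicz inequality:
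$$C\log\dist(\cdot,Z)-C\le u_Z\le\log\dist(\cdot,Z)+C,\qquad Z[s]\cap Z'[s]\subset(Z\cap Z')[s/C]\quad(s\gg1).$$

Write $Y=X^m$, $\theta=\sum\pr_i^*\omega$ and $\delta=u_\Delta=\log\dist(\cdot,\Delta)+O(1)$. Fix $K_0$ such that $\delta$ is $(K_0-1)\theta$-psh. Let $R$ be the density current given by a sequence $\lambda_j$, and put $t_j=\log|\lambda_j|$. Over a chart of $X$ one can compute $R$ with the map $\varrho(x)=(x_1-x_m,\ldots,x_{m-1}-x_m,x_m)$ in place of $\tau$; see \cite{DS} and \cite[\S2]{KV}. If we transport all objects by $A_{\lambda_j}\circ\varrho$, then
\begin{equation}\label{eq:rescale}
\bT\to R,\qquad \pr_i^*\omega\to\pi^*\omega,\qquad e^{2(\delta+t_j)}\to e^{2\delta_0},
\end{equation}
where $e^{2\delta_0}$ is a Hermitian metric on $N\Delta$. The first limit is weak. The other two hold locally in $\mathcal C^\infty$, by Taylor's formula. In particular $h(T_1,\ldots,T_m)\le\min q_i$.

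Let $S$ be a positive closed current of bidimension $(d,d)$ on a compact manifold with K\"ahler form $\Omega$, and let $\phi,\Psi$ be continuous $\Omega$-psh functions. The comparison principle states that
\begin{equation}\label{eq:comp}
\int_{\{\Psi<\phi\}}S\wedge(\Omega+\ddc\phi)^d\le\int_{\{\Psi\le\phi\}}S\wedge(\Omega+\ddc\Psi)^d.
\end{equation}
Indeed, the measures associated with $\max(\phi,\Psi)$ and with $\Psi$ have the same mass, and they agree on $\{\Psi>\phi\}$. For $K$ large, the \textbf{loss of mass} of $S$ along $Z$ is
$$L_{S,Z}(K)=\int S\wedge(K\Omega)^d-\int_{\{u_Z>-\infty\}}S\wedge(K\Omega+\ddc u_Z)^d.$$
Suppose that $v$ is continuous and $K\Omega$-psh, and that $v-u_Z$ is constant on $\{u_Z>-s\}$. By Stokes' theorem, the mass of $S\wedge(K\Omega+\ddc v)^d$ on $\{u_Z\le-s\}$ depends only on $s$, and it decreases to $L_{S,Z}(K)$ as $s\to\infty$. In particular $L_{S,Z}(K)\ge0$. We take $\Omega=\omega$ on $X$ and $\Omega=\theta$ on $Y$.

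\begin{lemma}\label{le:loss}
Let $T\neq0$ be a positive closed current on $X$, let $W$ be an irreducible subvariety and put $h=h(T,[W])$. Then $L_{T,W}(K)=O(K^h)$ as $K\to\infty$. If $h=-\infty$, then $L_{T,W}(K)=0$ for $K$ large.
\end{lemma}

\begin{proof}
Let $(d,d)$ be the bidimension of $T$ and let $w=\dim W$. If $W=X$, the density current is $\pi^*T$, so $h=d$ and the lemma is clear. Assume $W\ne X$. Put $S=T\otimes[W]$ and use the above notation with $m=2$. Taking $v=\chi(\delta+t_j)$ and using \eqref{eq:rescale}, we get
\begin{equation}\label{eq:lossdiag}
L_{S,\Delta}(K)\le\int_{\{\delta_0\le2\}}R\wedge\big(2K\pi^*\omega+\ddc\chi(\delta_0)\big)^{d+w}.
\end{equation}
The right-hand side is a polynomial in $K$ of degree at most $h$.

Choose $0<\epsilon<1$ such that $\{u_W\le-t\}\subset W[2\epsilon t]$ for $t$ large. Put
$$u_t=\max(u_W,-t),\qquad\gamma_t=\tfrac12\log(e^{2\delta}+e^{-2\epsilon t}),\qquad\phi(x,y)=u_t(x)+\gamma_t(x,y).$$
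Let $x\in W[2\epsilon t]$. The set $\{y:\delta(x,y)\le-\epsilon t\}$ contains a ball of radius $\gtrsim e^{-\epsilon t}$ centered on $W$. On this set $K_0\omega+\ddc_y\gamma_t\gtrsim e^{2\epsilon t}\omega$, by the last limit in \eqref{eq:rescale}. By Lelong's lower bound for volumes, the mass of $[W]\wedge(K_0\omega+\ddc_y\gamma_t)^w$ there is at least a constant $c>0$. Keeping one term of the binomial expansion, we obtain
$$\int_{\{\delta\le-\epsilon t\}}S\wedge\big((K+K_0)\theta+\ddc\phi\big)^{d+w}\ge c\int_{\{u_W\le-t\}}T\wedge(K\omega+\ddc u_t)^d\ge c\,L_{T,W}(K).$$
Let $B=8/\epsilon$ and $\Psi=B(\delta+\epsilon t)_+-3t$. Since $-2t\le\phi\le1$, we have
$$\{\delta\le-\epsilon t\}\subset\{\Psi<\phi\}\subset\{\Psi\le\phi\}\subset\{\delta\le-\epsilon t/2\}.$$
Apply \eqref{eq:comp} and let $t\to\infty$. For $K$ large this gives $c\,L_{T,W}(K)\le B^{d+w}L_{S,\Delta}((K+K_0)/B)$, and \eqref{eq:lossdiag} concludes the proof.
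\end{proof}

\section{Distinguished subvarieties}\label{sec:dist}

If $q=0$, the $T_i$ are measures and $R$ is carried by their common atoms $a$. These satisfy $e(\{a\})=0$, so Theorem \ref{th:main} holds. Assume from now on that $q\ge1$. The trace measure of $\bT$ is proportional to the product of those of the $T_i$, one of which has no atoms. Hence $\bT$ has no mass on $\Delta$, and \eqref{eq:rescale} gives $R\wedge\pi^*\omega^q=0$. It follows that $R$ has no mass on the zero section, because its restriction there is a positive closed current on $\Delta$ of bidimension $(q,q)$.

Fix $0\le\ell<q$ and put $b=q-\ell$. On $Y\setminus\Delta$ define
$$\beta=K_0\theta+\ddc\delta\ge\theta,\qquad\Gamma=\bT\wedge\theta^\ell\wedge\beta^{b-1}.$$
The current $\Gamma$ is positive and closed of bidimension $(1,1)$. Since losses of mass are non-negative, $\Gamma\wedge\beta$ has finite mass. So do $\Gamma\wedge\theta$ and $\Gamma\wedge\ddc\delta$. Put $\widetilde\chi(s)=\int_{-\infty}^s(\chi')^b$ and
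$$\nu_t=\widetilde\chi''(\delta+t)\,d\delta\wedge d^c\delta\wedge\Gamma,\qquad\mu_t=(\pr_m)_*\nu_t.$$
The positive measure $\nu_t$ is supported in $\{|\delta+t|\le1\}$. One may view $\mu_t$ as the distribution of the intersection at the scale $e^{-t}$.

\begin{lemma}\label{le:semi}
$(a)$ The mass of $\mu_t$ has a finite limit. For every subvariety $Z\subset X$,
$$\Lambda(Z):=\lim_{\epsilon\to0}\liminf_{t\to\infty}\mu_t(Z[\epsilon t])=\lim_{\epsilon\to0}\limsup_{t\to\infty}\mu_t(Z[\epsilon t]).$$

$(b)$ Let $v_j,v\le0$ be $C\omega$-psh functions such that the $e^{v_j}$ are continuous and converge uniformly to $e^v$. Assume that $v$ has analytic singularities with polar set $Z$. Then for every $\epsilon>0$ and every sequence $t_j\to\infty$,
$$\limsup_{j\to\infty}\mu_{t_j}\{v_j\le-\epsilon t_j\}\le\Lambda(Z).$$
\end{lemma}

\begin{proof}
We may assume $C\ge K_0$. Let $g$ be a continuous $C\theta$-psh function on $Y\setminus\Delta$ with $\delta\le g\le0$. As $\widetilde\chi(\delta+t)$ has compact support in $Y\setminus\Delta$, integration by parts gives the Lelong--Jensen formula
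$$\int g\,d\nu_t+\int g\,\widetilde\chi'(\delta+t)\,\ddc\delta\wedge\Gamma=\int\widetilde\chi(\delta+t)\,\ddc g\wedge\Gamma.$$
We have $|g|\,\widetilde\chi'(\delta+t)\le\min(|\delta|,t+1)$. So the second integral is $o(t)$, uniformly in $g$, by dominated convergence. Therefore
\begin{equation}\label{eq:jensen}
\frac1t\int|g|\,d\nu_t=C\int\theta\wedge\Gamma-\int\frac{\widetilde\chi(\delta+t)}t\,(C\theta+\ddc g)\wedge\Gamma+o(1).
\end{equation}
The functions $\widetilde\chi(\delta+t)/t$ are bounded and tend to $1$ locally uniformly on $Y\setminus\Delta$. Since the left-hand side is non-negative, Fatou's lemma shows that $(C\theta+\ddc g)\wedge\Gamma$ has finite mass. Hence \eqref{eq:jensen} has a finite limit. For $g=\delta$ this gives the convergence of the mass $\|\mu_t\|$.

For $g=\max(\delta,v\circ\pr_m)$, we get that $I_t(v)=\int\min(1,|v|/t)\,d\mu_t$ has a limit $I(v)$. The functions $g_j$ associated with the $v_j$ converge to $g$ locally uniformly, so the positive measures $(C\theta+\ddc g_j)\wedge\Gamma$ converge weakly on $Y\setminus\Delta$. Then \eqref{eq:jensen} gives $\limsup I_{t_j}(v_j)\le I(v)$. We apply these two facts to $v/\epsilon$ and $v_j/\epsilon$, and observe that
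$$\mu_t\{v\le-\epsilon t\}\le I_t(v/\epsilon)\le\mu_t\{v\le-\epsilon^2t\}+\epsilon\|\mu_t\|.$$
By the \L ojasiewicz inequality, both limits in $(a)$ are equal to $\sup_\epsilon I(v/\epsilon)$. Assertion $(b)$ follows as well.
\end{proof}

For an irreducible subvariety $W$ put
$$c(W)=\Lambda(W)-\sup_{Z\subsetneq W}\Lambda(Z),$$
where $Z$ may be reducible or empty. We call $W$ \textbf{distinguished} (for the integer $\ell$) if $c(W)>0$. No choice of density current enters this definition. The first part of the next proof is the usual description of measures on Noetherian spaces; compare \cite{Gig}.

\begin{lemma}\label{le:carry}
There are at most countably many distinguished subvarieties. For every density current $R$, the current $R\wedge\pi^*\omega^\ell$ lies over their union.
\end{lemma}

\begin{proof}
Lemma \ref{le:semi}$(a)$ and the \L ojasiewicz inequality give
$$\Lambda(Z\cup Z')+\Lambda(Z\cap Z')=\Lambda(Z)+\Lambda(Z').$$
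By Noetherian induction, $\Lambda(Z)=\sum_{W\subset Z}c(W)$: use this identity when $Z$ is reducible, and the definition of $c(Z)$ when it is irreducible. In particular $\sum c(W)=\Lambda(X)<\infty$, which proves the first assertion. A limit value $\mu_\infty$ of $\mu_t$ has mass $\Lambda(X)$ and satisfies $\mu_\infty(Z)\ge\Lambda(Z)$ for all $Z$. So it is carried by the distinguished subvarieties.

We now use \eqref{eq:rescale}. The rescaled forms $\beta$ converge to $\beta_0=K_0m\,\pi^*\omega+\ddc\delta_0$, which is the pull-back of a K\"ahler form on $\PP(N\Delta)$. Thus $\beta_1=\beta_0+d\delta_0\wedge d^c\delta_0$ is strictly positive outside the zero section. Since $\Gamma\wedge\beta$ has finite mass on $Y\setminus\Delta$, its mass on $\{|\delta+t|\le2\}$ tends to $0$. Hence $R\wedge\pi^*\omega^\ell\wedge\beta_0^b=0$ on $\{|\delta_0|<2\}$, and the rescaled measures $\nu_{t_j}$ converge to
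$$\frac{m^\ell}b\,\widetilde\chi''(\delta_0)\,R\wedge\pi^*\omega^\ell\wedge\beta_1^b.$$
The image of this measure by $\pi$ is $\lim\mu_{t_j}$. This proves the second assertion on the shell $\{\widetilde\chi''(\delta_0)>0\}$. It then holds everywhere, because $R$ is invariant under dilations and has no mass on the zero section.
\end{proof}

We next show that independent random points near a distinguished subvariety are in general position.

\begin{lemma}\label{le:generic}
Let $W$ be distinguished and put $c=c(W)$. There is $0<\epsilon_0<1$ such that for every $N\ge1$, every subvariety $Z\subset X^N$ not containing $W^N$, and every $\epsilon>0$,
$$\liminf_{t\to\infty}\mu_t^{\otimes N}\big(W[\epsilon_0t]^N\setminus Z[\epsilon t]\big)\ge(c/2)^N.$$
\end{lemma}

\begin{proof}
Choose $\epsilon_0$ with $\liminf\mu_t(W[\epsilon_0t])\ge\Lambda(W)-c/2$. Given $\eta>0$, choose $Z_0\subsetneq W$ and then $\epsilon_1>0$ such that
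$$\Lambda(Z_0)\ge\Lambda(W)-c-\eta,\qquad\liminf\mu_t(Z_0[\epsilon_1t])\ge\Lambda(Z_0)-\eta.$$
Let $\mu'_t$ be the restriction of $\mu_t$ to $W[\epsilon_0t]\setminus Z_0[\epsilon_1t]$. Since $\Lambda(Z_0)\le\Lambda(W)-c$, we have $\liminf\|\mu_t'\|\ge c/2$. As $\eta$ is arbitrary, it suffices to prove that
\begin{equation}\label{eq:generic}
\limsup_{t\to\infty}(\mu'_t)^{\otimes N}(Z[\epsilon t])\le2N\eta\,\Lambda(X)^{N-1}.
\end{equation}

Consider first $v_j$ and $v$ as in Lemma \ref{le:semi}$(b)$, and assume that the polar set $Z'$ of $v$ is strictly contained in $W$. For some $\epsilon'>0$ and $j$ large, the set $\{u_{Z_0}+v_j\le-\epsilon't_j\}$ contains both $Z_0[\epsilon_1t_j]$ and $\{v_j\le-\epsilon t_j\}$. That lemma, applied to $u_{Z_0}+v_j$, gives
\begin{equation}\label{eq:onevar}
\limsup_{j\to\infty}\mu'_{t_j}\{v_j\le-\epsilon t_j\}\le\Lambda(Z_0\cup Z')-\Lambda(Z_0)+\eta\le2\eta.
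\end{equation}

We prove \eqref{eq:generic} by induction on $N$. After decreasing $\epsilon$, we may replace $Z$ by $Z\cap W^N$. The case $N=1$ then follows from \eqref{eq:onevar}. For $N>1$ put $V=W^{N-1}$, so that $Z\subsetneq V\times W$. By Hironaka's flattening theorem \cite{Hir} and desingularization, there are a modification $\sigma:\widetilde V\to V$, with $\widetilde V$ smooth, and a subspace $\widetilde Z\subset\widetilde V\times W$ which is flat over $\widetilde V$ and agrees with the inverse image of $Z$ outside $\sigma^{-1}(V_0)\times W$, for some subvariety $V_0\subsetneq V$. By flatness, every fiber of $\widetilde Z$ over $\widetilde V$ is strictly contained in $W$.

Define $u_{\widetilde Z}$ on $\widetilde V\times X$. The functions $u_{\widetilde Z}(\xi,\cdot)$ are uniformly quasi-psh, and their exponentials depend continuously on $\xi$. Since $\widetilde V$ is compact, \eqref{eq:onevar} implies that for every $\epsilon'>0$,
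\begin{equation}\label{eq:uniform}
\limsup_{t\to\infty}\ \sup_{\xi\in\widetilde V}\ \mu'_t\{u_{\widetilde Z}(\xi,\cdot)\le-\epsilon't\}\le2\eta.
\end{equation}
Given $a\in X^{N-1}$, choose $\xi$ such that $\sigma(\xi)$ is a point of $V$ nearest to $a$. If $(a,y)\in Z[\epsilon t]$, then $(\sigma(\xi),y)$ is within $2e^{-\epsilon t}$ of $Z$. The Nullstellensatz on $\widetilde V\times X$ gives
$$u_{\widetilde Z}(\xi,y)+u_{V_0}(\sigma(\xi))\le C^{-1}u_Z(\sigma(\xi),y)+C.$$
So there is $\epsilon'>0$ such that, for $t$ large, either $a\in V_0[\epsilon't]$ or $u_{\widetilde Z}(\xi,y)\le-\epsilon't$. The induction hypothesis, \eqref{eq:uniform} and Fubini's theorem now give \eqref{eq:generic}.
\end{proof}

\section{The energy of a configuration of points}\label{sec:energy}

In this section $k$ is larger than a constant depending only on $(X,\omega)$, and $t\ge1$. Constants denoted by $C,C_0,C_1$ do not depend on $k$, on $t$ or on the number of points. Terms $O(1)$ may depend on $k$ and on the number of points, but not on $t$ or on the position of the points.

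\subsection{Envelopes}
For a bounded $k\omega$-psh function $u$ put
$$\MA(u)=(k\omega+\ddc u)^n,\qquad\cE(u)=\sum_{j=0}^n\int_Xu\,(k\omega+\ddc u)^j\wedge(k\omega)^{n-j}.$$
For a continuous function $f$, let $Pf$ be the largest $k\omega$-psh function below $f$, and put $\cF(f)=-\cE(Pf)$. The functional $\cF$ is decreasing, and Lipschitz for the uniform norm. We need four standard facts; see \cite{BB,GZ} for the first three and \cite[\S6]{BBGZ} for the last.

\smallskip
(E1) $Pf$ is continuous and $\MA(Pf)$ is carried by $\{Pf=f\}$.

(E2) $\cE(v)-\cE(u)\le(n+1)\int(v-u)\MA(u)$.

(E3) If $u\le v$, then $\MA(u)\le\MA(v)$ on $\{u=v\}$.

(E4) A continuous family of continuous $k\omega$-psh functions, parametrized by the boundary of a disc $D$, extends to a continuous function $U$ on $\overline D\times X$ which is $k\omega$-psh on $D\times X$ and for which $\zeta\mapsto\cE(U(\zeta,\cdot))$ is harmonic.
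\smallskip

For continuous functions $f_1,\ldots,f_N\le0$, define
$$\mathcal D(f_1,\ldots,f_N)=\sum_\alpha\cF(f_\alpha)-\cF(\min_\alpha f_\alpha).$$
The following lemma is a form of the diamond inequality of \cite{DDL}. We include a proof.

\begin{lemma}\label{le:defect}
$\mathcal D$ is decreasing in each argument. In particular $\mathcal D\ge\mathcal D(0,\ldots,0)=0$.
\end{lemma}

\begin{proof}
We have to show that $\cF(\min(g,\varphi))-\cF(g)\le\cF(\min(f,\varphi))-\cF(f)$ when $g\le f$. Put $g_s=\min(g,\varphi+s)$, $f_s=\min(f,\varphi+s)$ and $\Omega=\{\varphi+s<g\}$. On $\Omega$, the measure $\MA(Pg_s)$ is carried by $\{Pg_s=\varphi+s\}$, where $Pg_s=Pf_s$. For $\epsilon>0$ we have $g_{s+\epsilon}-g_s\le\epsilon\mathbf 1_\Omega\le f_s-f_{s-\epsilon}$. So (E1)--(E3) give
$$\cF(g_s)-\cF(g_{s+\epsilon})\le(n+1)\epsilon\int_\Omega\MA(Pg_s)\le(n+1)\epsilon\int_\Omega\MA(Pf_s)\le\cF(f_{s-\epsilon})-\cF(f_s).$$
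Sum over $s=0,\epsilon,2\epsilon,\ldots$ and let $\epsilon\to0$.
\end{proof}

\subsection{Plurisubharmonic variation}
Let $\gamma$ be the function $u_Z$ for the diagonal $Z$ of $X^2$. For $\kappa\in\{1,2\}$ put
$$\hat f^\kappa_x=\max\big(\kappa\,\gamma(x,\cdot)+\kappa\log\sqrt k,\ -t\big),\qquad f^\kappa_x=\min(\hat f^\kappa_x,0),$$
$$F_\kappa(x_1,\ldots,x_N)=\cF(\min_\alpha f^\kappa_{x_\alpha}).$$
The function $F_\kappa$ is continuous and symmetric. Since $\gamma=\log\dist+O(1)$,
\begin{equation}\label{eq:move}
f^\kappa_x=f^\kappa_{x'}+O(1)\quad\text{when}\quad\dist(x,x')=O(e^{-t/\kappa}).
\end{equation}

The next result is in the spirit of the variation theorems of Yamaguchi \cite{Yam} and Berndtsson \cite{Ber}. What matters for us is that the constant does not depend on $N$.

\begin{proposition}\label{pr:psh}
There is $C_0$ such that $\ddc F_\kappa\ge-C_0k\sum_\alpha\pr_\alpha^*\omega$ on $X^N$.
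\end{proposition}

\begin{proof}
The function $\hat f^\kappa_x$ is $k\omega$-psh, and we claim that
\begin{equation}\label{eq:mass}
\int_{\{f^\kappa_x<0\}}\MA(\hat f^\kappa_x)\le C.
\end{equation}
By Stokes' theorem we may replace $\hat f^\kappa_x$ by $\max(\hat f^\kappa_x,-1)$. On a ball of radius $Ck^{-1/2}$ around $x$, this function and a local potential of $k\omega$ are bounded independently of $k$ and $t$. After a dilation by $\sqrt k$, the claim follows from the Chern--Levine--Nirenberg inequality.

Fix points $x_\alpha$ and tangent vectors $v_\alpha$. In charts from a fixed finite atlas, put $x_\alpha(\zeta)=x_\alpha+\zeta v_\alpha$ for $|\zeta|\le r$, with $r$ small. Let $U$ be given by (E4) for the boundary values $P(\min f^\kappa_{x_\alpha(\zeta)})$, $|\zeta|=r$, and write $U_0=U(0,\cdot)$. By the maximum principle $U\le0$. We show that
\begin{equation}\label{eq:U0}
U_0\le f^\kappa_{x_\alpha}+Ckr^2|v_\alpha|^2\quad\text{for every }\alpha.
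\end{equation}

It is enough to consider a point $y=x_\alpha+\xi$ with $0<|\xi|\le Ck^{-1/2}$. The function $e^{2\gamma(x,x+\xi)}$ is smooth, and it equals a positive Hermitian form in $\xi$ up to $O(|\xi|^3)$. Hence the first and second derivatives of $(x,s)\mapsto\gamma(x,x+e^s\xi)$ are bounded for $|s|\le1$, uniformly in $\xi$, and its derivative $\partial/\partial s$ is $\frac12+O(|\xi|)$. So we can choose $\sigma\in\C$, with $|\sigma|\le C|v_\alpha|$, such that the holomorphic disc $y(\zeta)=x_\alpha(\zeta)+e^{\sigma\zeta}\xi$ makes the linear term in $\zeta$ vanish:
$$\gamma(x_\alpha(\zeta),y(\zeta))\le\gamma(x_\alpha,y)+C|\zeta v_\alpha|^2.$$
It follows that $U(\zeta,y(\zeta))\le f^\kappa_{x_\alpha}(y)+Cr^2|v_\alpha|^2$ for $|\zeta|=r$. Since $|y'(\zeta)|\le C|v_\alpha|$, the function $U(\zeta,y(\zeta))+Ck|\zeta v_\alpha|^2$ is subharmonic. This gives \eqref{eq:U0}.

Let $u=P(\min f^\kappa_{x_\alpha})$. By (E1), $\MA(u)$ is carried by the set $\{u=0\}$, where $U_0\le u$, and by the sets $\{u=f^\kappa_{x_\alpha}<0\}$. Each of the latter has mass at most $C$, by (E3) and \eqref{eq:mass}. So (E2) and \eqref{eq:U0} give
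$$\cE(u)-\cE(U_0)\ge-Ckr^2\sum_\alpha|v_\alpha|^2.$$
By (E4), the left-hand side is the mean of $F_\kappa(x(\zeta))$ on $|\zeta|=r$ minus its value at $\zeta=0$. We let $r\to0$ and apply the Blaschke--Privalov criterion on complex lines in the charts.
\end{proof}

\subsection{Asymptotics}
Call $x_1,\ldots,x_N$ \textbf{separated} if their mutual distances exceed $C_1k^{-1/2}$, where $C_1$ is a large constant.

\begin{lemma}\label{le:asym}
$(a)$ If $x_1,\ldots,x_N$ are separated, and in particular if $N=1$, then $F_\kappa(x_1,\ldots,x_N)=\kappa^nNt+O(1)$.

$(b)$ If $\rho=\dist(x,x')$ is small, then $F_1(x,x')\ge t+\frac12(t+\log\rho)_+-O(1)$.
\end{lemma}

\begin{proof}
Take coordinates $z$ centered at $x$, from a bounded family of charts onto the unit ball, and a cut-off function $\chi_0$ equal to $1$ for $|z|\le1/2$. We use $v=\chi_0\max(\varphi,-t)$, where $\varphi$ is one of
$$\varphi_1=\kappa\max_j\log|z_j|,\qquad\varphi_2=\max\big(s\log|z_1(z_1-\rho)|,\ \log|z_2|,\ldots,\log|z_n|\big),$$
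with $\frac12\le s\le1$. Both $\varphi$ and its gradient are uniformly bounded for $|z|\ge1/4$, so $v$ is $k\omega$-psh. We may assume that $t$ is large.

Write $\omega=\omega'+\ddc g$, with $g$ smooth and $\omega'=0$ for $|z|\le1/2$. Integration by parts shows that $\int|v|\,\omega\wedge S=O(1)$ for each product $S$ of $n-1$ factors equal to $k\omega$ or to $k\omega+\ddc v$. On $\{|z|<1/2\}$, the measure $\sigma=(\ddc v)^n$ is carried by $\{\varphi=-t\}$. Its mass is $M=\kappa^n$ for $\varphi_1$ and $M=2s$ for $\varphi_2$. On the same ball, $0\le\MA(v)-\sigma\le nk\,\omega\wedge(k\omega+\ddc v)^{n-1}$. Therefore
\begin{equation}\label{eq:test}
\int|v|\,(\MA(v)-\sigma)=O(1)\qquad\text{and}\qquad\cE(v)=-Mt+O(1).
\end{equation}

For $\varphi=\varphi_1$ we have $v=f^\kappa_x+O(1)$, hence $Pf^\kappa_x=v+O(1)$. This gives $(a)$ for $N=1$. For separated points we make the same construction in dilated coordinates, so that the functions $v_\alpha$ are supported in disjoint balls of radius $C_1k^{-1/2}/3$. Then $\ddc v_\alpha\ge-CC_1^{-2}k\omega\ge-k\omega$. So $\sum v_\alpha$ is $k\omega$-psh, it equals $\min f^\kappa_{x_\alpha}+O(1)$, and its energy is $\sum\cE(v_\alpha)$. This proves $(a)$.

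For $(b)$, changing $\rho$ by a bounded factor, we may assume that $x'=(\rho,0,\ldots,0)$. By $(a)$ we may also assume $\rho\ge e^{-t}$. Take $\varphi=\varphi_2$ with $s=t/(t+|\log\rho|)$, and put $f=\min(f^1_x,f^1_{x'})$. On $\{\varphi\le-t\}$ we have $|z_1(z_1-\rho)|\le\rho e^{-t}$, so $\min(|z_1|,|z_1-\rho|)\le2e^{-t}$. Thus $f\le-t+O(1)$ on the support of $\sigma$. Since $f\le0$, (E2) and \eqref{eq:test} give
$$\cF(f)\ge-\cE(v)-(n+1)\int(f-v)\MA(v)\ge2st-O(1).$$
Finally $2st=t+s(t+\log\rho)\ge t+\frac12(t+\log\rho)$.
\end{proof}

For $a=(a^1,\ldots,a^N)\in X^N$ put
$$G_t(a)=F_2(a)-2^nNt.$$
By Lemmas \ref{le:defect} and \ref{le:asym},
\begin{equation}\label{eq:G}
G_t(a)=-\mathcal D(f^2_{a^1},\ldots,f^2_{a^N})+O(1)\le O(1).
\end{equation}
This function plays the role of the logarithm of a confluent Vandermonde determinant.

\begin{lemma}\label{le:vander}
There are $\epsilon>0$ and a subvariety $Z\subset X^N$, containing no separated configuration, such that $G_t\ge-t/50$ outside $Z[\epsilon t]$ for $t$ large.
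\end{lemma}

\begin{proof}
The $G_t$ are uniformly quasi-psh and uniformly bounded above. They are also uniformly bounded on the open set of separated configurations, which we may assume to be non-empty. So they have a limit value $G_\infty$ in $L^1$, which is quasi-psh and bounded on that set. Since $f^2_x$ decreases with $t$, Lemma \ref{le:defect} and \eqref{eq:G} give $G_\infty\le G_t+O(1)$.

Let $j=50nN$, and let $Z$ be the zero set of the multiplier ideal sheaf of $jG_\infty$, which is coherent by Nadel's theorem. It contains no separated configuration. If $g$ is a local generator of this sheaf, the local integrals of $|g|^2e^{-2jG_t}$ are bounded independently of $t$. By \eqref{eq:move}, $G_t$ has oscillation $O(1)$ on balls of radius $e^{-t/2}$. The mean value inequality on such balls gives
$$G_t\ge\frac1j\log|g|-\frac{nN}{2j}\,t-O(1)=\frac1j\log|g|-\frac t{100}-O(1).$$
We conclude with the \L ojasiewicz inequality.
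\end{proof}

\section{Counting the diagonals}\label{sec:count}

Fix $0\le\ell<q$ and a subvariety $W$ of dimension $w$ which is distinguished for $\ell$. By Lemma \ref{le:carry}, Theorem \ref{th:main} will follow once we show that $e(W)\ge\ell$.

Let $c=c(W)$, and let $\epsilon_0$ be as in Lemma \ref{le:generic}. For $k$ large, $W$ contains $N$ separated points with
\begin{equation}\label{eq:N}
N\ge C^{-1}\vol(W)\,k^w,
\end{equation}
as one sees by taking a maximal separated set in a large compact part of $W_{\rm reg}$. We fix $k$ and $N$, and let $t$ tend to infinity.

A point of $Y^N$ is written $x=(x^1,\ldots,x^N)$, with $x^\alpha=(x^\alpha_1,\ldots,x^\alpha_m)$. Put $a^\alpha=x^\alpha_m$ and $\delta_\alpha=\delta(x^\alpha)$. Let $\theta_\alpha$ be the form $\theta$ in the variable $x^\alpha$, and put
$$\Theta=\sum_\alpha\theta_\alpha,\qquad K=(2C_0+1)k+K_0.$$

\begin{proposition}\label{pr:lower}
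For $t$ large there are a continuous $K\Theta$-psh function $\phi\le mNt$ on $Y^N$ and a Borel set $\cG'$ with the following properties. On $\cG'$ we have $\phi>0$ and $u_W(x^\alpha_i)\le-\epsilon_0t/2$ for all $i$ and $\alpha$. Moreover
\begin{equation}\label{eq:lower}
\liminf_{t\to\infty}\int_{\cG'}\bT^{\otimes N}\wedge(K\Theta+\ddc\phi)^{Nq}\ge N!^{m-1}\,\frac{(Nq)!}{q!^N}\Big(\frac{c\,k^\ell}{2\cdot4^q}\Big)^N.
\end{equation}
\end{proposition}

\begin{proof}
Put $\Phi(x)=F_1\big((x^\alpha_i)_{i,\alpha}\big)-Nt$ and $G(x)=G_t(a^1,\ldots,a^N)$. By Proposition \ref{pr:psh}, both are $C_0k\Theta$-psh. Lemmas \ref{le:defect} and \ref{le:asym} give $\Phi\le(m-1)Nt+O(1)$. Together with \eqref{eq:move}, they also give
\begin{equation}\label{eq:up}
\Phi\le O(1)\quad\text{if }\max\delta_\alpha\le-t+1,
\end{equation}
\begin{equation}\label{eq:collide}
G\le-2^nt+O(1)\quad\text{if }\dist(a^\alpha,a^{\alpha'})=O(e^{-t/2})\text{ for some }\alpha\ne\alpha'.
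\end{equation}
Assume that $\max\delta_\alpha\le-t/2$, and put $f_\alpha=\min_if^1_{x_i^\alpha}$. By \eqref{eq:move} and the inequality $f_y^2\le f_y^1$, we have $f^2_{a^\alpha}\le f_\alpha+O(1)$. So $-\mathcal D(f_1,\ldots,f_N)\ge G-O(1)$, by Lemma \ref{le:defect} and \eqref{eq:G}. We bound $\cF(f_\alpha)$ from below by applying Lemma \ref{le:asym}$(b)$ to $a^\alpha$ and to the point $x_i^\alpha$ farthest from it. This yields
\begin{equation}\label{eq:down}
\Phi\ge\frac12\sum_\alpha(\delta_\alpha+t)_++G-O(1)\quad\text{if }\max\delta_\alpha\le-t/2.
\end{equation}

Define
$$\Omega=\{\max\delta_\alpha<-t/2,\ G>-t/8\},\qquad\psi=\frac14\sum_\alpha\chi(\delta_\alpha+t)+2G+\frac t{16}.$$
By \eqref{eq:down} and \eqref{eq:G}, on the boundary of $\Omega$ we have
$$\Phi-\psi\ge\frac14\sum_\alpha(\delta_\alpha+t)_+-G-\frac t{16}-O(1)\ge\frac t{16}-O(1)>0.$$

Let the group $\mathfrak S_N^{m-1}$ act on $Y^N$ by permuting $x_i^1,\ldots,x_i^N$ for each $i<m$. This action preserves $\bT^{\otimes N}$, $\Theta$, $\Phi$ and $G$. The $N!^{m-1}$ images of $\overline\Omega$ are pairwise disjoint. Indeed, at a common point of two of them, some $x_i^\alpha$ would be within $O(e^{-t/2})$ of two of the points $a^1,\ldots,a^N$, and \eqref{eq:collide} would contradict $G\ge-t/8$. We can therefore put $\phi=\max(\Phi,\psi\circ\sigma^{-1})$ on $\sigma\Omega$ for each $\sigma$ in the group, and $\phi=\Phi$ elsewhere. This function is continuous, invariant and $K\Theta$-psh, and $\phi\le mNt$ for $t$ large.

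Let $Z$ and $\epsilon$ be given by Lemma \ref{le:vander}. By our choice of $N$, the set $Z$ does not contain $W^N$. Put
$$\cG=\big\{x:\ |\delta_\alpha+t|\le1\text{ for all }\alpha,\quad(a^1,\ldots,a^N)\in W[\epsilon_0t]^N\setminus Z[\epsilon t]\big\},$$
and let $\cG'$ be the union of its images under the group. On $\cG$, every $x_i^\alpha$ is within $O(e^{-\epsilon_0t})$ of $W$, so $u_W(x_i^\alpha)\le-\epsilon_0t/2$. We also have $G\ge-t/50$ there. Hence $\cG\subset\Omega$, and \eqref{eq:up} gives $\psi\ge t/16-t/25>\max(\Phi,0)$ on $\cG$.

So $\phi=\psi$ near $\cG$, and there $K\Theta+\ddc\phi\ge\sum_\alpha\xi_\alpha$, where $\xi_\alpha$ is the form
$$\xi=k\theta+\tfrac14\big(K_0\theta+\ddc\chi(\delta+t)\big)$$
in the variable $x^\alpha$. The difference is a positive closed current with continuous potentials, so the inequality passes to powers. Since
$$\xi\ge k\theta+\tfrac14\big(\chi'(\delta+t)\beta+\chi''(\delta+t)\,d\delta\wedge d^c\delta\big)$$
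and $\widetilde\chi''=b(\chi')^{b-1}\chi''$, we have $\bT\wedge\xi^q\ge4^{-q}k^\ell\nu_t$. Therefore, on $\cG$,
$$\bT^{\otimes N}\wedge(K\Theta+\ddc\phi)^{Nq}\ge\frac{(Nq)!}{q!^N}(\bT\wedge\xi^q)^{\otimes N}\ge\frac{(Nq)!}{q!^N}(4^{-q}k^\ell)^N\nu_t^{\otimes N}.$$
By Lemma \ref{le:generic}, $\liminf\nu_t^{\otimes N}(\cG)\ge(c/2)^N$. Adding over the disjoint images of $\cG$ gives \eqref{eq:lower}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
We bound the integral in \eqref{eq:lower} from above. Put $h_i=h(T_i,[W])$, $s=\epsilon_0t/2$, $B=8mq/\epsilon_0$ and
$$\Psi(x)=B\sum_{i,\alpha}\big(u_W(x_i^\alpha)+s\big)_+.$$
The constant $B$ does not depend on $k$, so $\Psi$ is $K\Theta$-psh when $k$ is large. On $\cG'$ we have $\Psi=0<\phi$. By \eqref{eq:comp}, our integral is at most the mass on $\{\Psi\le mNt\}$ of
$$\bT^{\otimes N}\wedge(K\Theta+\ddc\Psi)^{Nq}=\frac{(Nq)!}{(q_1!\cdots q_m!)^N}\,(\rho_1\otimes\cdots\otimes\rho_m)^{\otimes N},$$
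where $\rho_i=T_i\wedge\big(K\omega+B\,\ddc(u_W+s)_+\big)^{q_i}$.

Call a point of $X$ near if $u_W\le-s/2$ at this point, and far otherwise. On $\{\Psi\le mNt\}$, at most $2mNt/(Bs)=N/(2q)$ of the points $x_i^\alpha$ are far. In what follows, $C'$ denotes constants which may depend on $W$ and on the $T_i$, but not on $k$ or $N$. The total mass of $\rho_i$ is at most $C'k^q$. As $t\to\infty$, its mass on the near points tends to $B^{q_i}L_{T_i,W}(K/B)$. By Lemma \ref{le:loss}, this limit is at most $C'k^{h_i}$, and it is zero if $h_i=-\infty$.

For each $i$, at least one of $x_i^1,\ldots,x_i^N$ is near. If some $h_i$ were $-\infty$, our integral would tend to $0$, contrary to \eqref{eq:lower}. So all the $h_i$ are non-negative. Summing over the at most $2^{mN}$ possible sets of far variables, we find that the upper limit of the integral is at most
$$\frac{(Nq)!}{(q_1!\cdots q_m!)^N}\,\big(C'k^{h_1+\cdots+h_m}\big)^N\,(k^q)^{N/(2q)}.$$
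We compare this with \eqref{eq:lower}, take $N$-th roots and use $N!\ge(N/3)^N$. This gives
$$N^{m-1}k^\ell\le C'k^{h_1+\cdots+h_m+1/2}.$$
Now use \eqref{eq:N} and let $k\to\infty$. Since $w$, $\ell$ and the $h_i$ are integers, we get $(m-1)w+\ell\le\sum h_i$, that is, $e(W)\ge\ell$. The theorem follows, with $\cW$ the family of subvarieties which are distinguished for some $\ell<q$.
\end{proof}

\begin{remark}
The proof also bounds volumes. The integral in \eqref{eq:lower} is at most $K^{Nq}\int\bT^{\otimes N}\wedge\Theta^{Nq}$. If $W$ has the largest possible dimension, that is, if $(m-1)w=q-\ell$, we deduce from \eqref{eq:N} that
$$c(W)\,\vol(W)^{m-1}\le C\,\|T_1\|\cdots\|T_m\|,$$
where $C$ does not depend on $W$ or on the currents.
\end{remark}

\section{Proper intersection}\label{sec:proper}

\subsection{Consequences of the main theorem}

\begin{proof}[Proof of Corollary \ref{cor:siu}]
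The first assertion follows from $e(W)\le q-(m-1)\dim W$. Let $\Sigma$ be the union of the members of $\cW$ other than $X$. The current $R'=\mathbf 1_{\pi^{-1}(X\setminus\Sigma)}R$ is closed, by the Skoda--El Mir theorem. Since $e(X)=n-p$, Theorem \ref{th:main} gives $R'\wedge\pi^*\omega^\ell=0$ for all $\ell>n-p$. If $p>n$, then $R'=0$. Otherwise the trivial extension of $R'$ to the projective compactification of $N\Delta$ is a positive closed current of minimal h-dimension, and such a current is a pull-back by \cite[Lemma 3.4]{DS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:test}]
Assume that $T_1,\ldots,T_{m-1}$ intersect every subvariety properly. This means that $h(T_i,[W])\le\dim W-p_i$ for $i<m$ and every irreducible $W$. Then $e(W)\le q_m-\sum_{i<m}p_i=n-p$, and we apply \eqref{eq:main}. The converse implication is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:11}]
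Assume $(ii)$. Let $W$ be irreducible of dimension $w$, and let $J$ be the set of indices $j$ such that $W\subset E_c(T_j)$ for some $c>0$. Then $w\le n-|J|$. For $j\notin J$, Siu's theorem shows that $\nu(T_j,\cdot)=0$ almost everywhere on $W$.

Let $R$ be a density current of $(T_j,[W])$, with $j\notin J$. By \eqref{eq:rescale}, $R\wedge\pi^*\omega^w$ is a limit of rescalings of $T_j\otimes([W]\wedge\omega^w)$. So its mass on a compact set is at most a constant times
$$\limsup_{r\to0}\int_Wr^{2-2n}\,\|T_j\|\big(B(y,r)\big)\,\omega^w(y),$$
which is zero by dominated convergence. Thus $h(T_j,[W])\le w-1$ for $j\notin J$, and
$$e(W)\le w-(m-|J|)\le n-m.$$
By \eqref{eq:main} the intersection is proper. The same argument applies to every subfamily.

Conversely, assume $(i)$. For $|J|=1$, condition $(ii)$ is Siu's theorem. For $|J|\ge2$, let $\pi^*S$ be a density current of $(T_j)_{j\in J}$, and let $x\in\bigcap_{j\in J}E_c(T_j)$. The Lelong number of $\bigotimes_{j\in J}T_j$ at $(x,\ldots,x)$ is at least a constant $c'>0$ independent of $x$. Lelong numbers are preserved by the maps $A_\lambda\circ\varrho$ and are upper semicontinuous under weak limits. Hence $\nu(S,x)=\nu(\pi^*S,x)\ge c'$. Since $S$ has bidegree $(|J|,|J|)$, Siu's theorem gives $(ii)$.
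\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nef}]
The hypothesis implies that $p\le n$ and that the intersection is not proper. By \eqref{eq:main}, there is $W$ with $e(W)>n-p\ge0$. Then $W\ne X$ and $\dim W\ge e(W)>0$. If $T_1$ intersected $W$ properly, we would have $e(W)\le q_2-p_1=n-p$. The same holds for $T_2$.
\end{proof}

\subsection{Algebraicity and non-uniqueness}
The subvarieties in Theorem \ref{th:main} are closed in $X$, although the density is a local notion. This gives an algebraicity criterion for germs.

\begin{corollary}
Let $H$ be a connected closed complex submanifold of an open set $V\subset X$. Assume that $T_i\ge[H]\wedge S_i$ on $V$ for $i=1,2$, where $S_1,S_2$ are smooth positive closed forms on $H$ with $S_1\wedge S_2\ne0$. Then $H$ is contained in a subvariety of $X$ of the same dimension.
\end{corollary}

\begin{proof}
Over $V$, every density current of $(T_1,T_2)$ dominates the pull-back of $S_1\wedge S_2$ to the normal bundle of the diagonal of $H^2$. The form $S_1\wedge S_2$ has bidimension $(\ell,\ell)$ with $\ell=q-\dim H$. By Corollary \ref{cor:siu}, a subset of $H$ of positive Lebesgue measure is covered by countably many subvarieties of $X$ of dimension at most $\dim H$. One of them contains $H$.
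\end{proof}

\begin{remark}\label{rk:nonunique}
A proper intersection may have several density currents. The following example uses a slow oscillation, as in Kiselman's examples of non-unique tangent cones \cite{Kis}. On $\PP^1\times\PP^1$, with coordinates $(z,z')$, put $s=-\log|z|$ and
$$u=\chi_0(z)\big(-C\log s+\varphi(z')\sin(\log s)\big).$$
Here $\chi_0$ is a cut-off function equal to $1$ near $0$, with small support, and $\varphi$ is smooth and non-constant. Near $z=0$, in the coordinates $(\log z,z')$, the complex Hessian of $\varphi\sin(\log s)$ has entries $O(s^{-2})$, $O(s^{-1})$ and $O(1)$. The term $-C\log s$ adds $C/(4s^2)$ to the first entry. So $T=C'\omega+\ddc u$ is positive for $C$ and $C'$ large, and its Lelong numbers vanish. By rescaling the potential, one sees that the density currents of $(T,[z=0])$ are the currents
$$\pi^*\big([z=0]\wedge(C'\omega+a\,\ddc\varphi)\big),\qquad-1\le a\le1,$$
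where $a$ is the limit of $\sin(\log\log|\lambda_j|)$.
\end{remark}

\end{document}
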